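\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\DeclareMathOperator{\Tr}{Trace}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\norm}{Norm}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
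\title[Serre's modularity and Fermat over cubic and quintic fields]{On Serre's modularity conjecture and Fermat's equation over all cubic and quintic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Serre's modularity conjecture in dimensions two and three implies the Asymptotic Fermat's Last Theorem over every cubic and every quintic number field, of any signature. This includes the fields with exceptional units, where the $S$-unit criteria fail. The Eichler--Shimura conjecture is not used. Half of the proof is unconditional: for all primes $p$ outside one finite set, every non-trivial solution of $a^p+b^p+c^p=0$ in any cubic or quintic field has $abc$ divisible by a prime above $2$.
\end{abstract}

\maketitle

\section{Introduction}

We study the Fermat equation with prime exponent $p$ over a number field $K$,
\begin{equation}\label{fermat}
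a^p+b^p+c^p=0, \hspace{1cm} a,b,c\in K .
\end{equation}
A solution is \emph{non-trivial} if $abc\neq0$. The \textbf{Asymptotic Fermat's Last Theorem} over $K$ says that only finitely many $p$ admit a non-trivial solution. It is conjectured to hold whenever $K$ contains no primitive cube root of unity $\omega$; see \cite{FKS} and \cite[Conjecture 5.1]{T2}.

Freitas and Siksek \cite{FS} proved it for totally real fields satisfying a condition on the $S$-unit equation $\lambda+\mu=1$, where $S$ is the set of primes above $2$. Freitas and Kraus \cite{FK} have recently proved it for almost all real quadratic fields. For fields with complex places, \c Seng\"un and Siksek \cite{SS} obtained an $S$-unit criterion from Serre's modularity conjecture and the Eichler--Shimura conjecture. \c Turca\c s \cite{T1,T2} used Serre's conjecture alone over the imaginary quadratic fields of class number one. When $2$ is inert, his result excludes the coprime solutions with $2\mid abc$ and $p\geq19$.

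There are two obstacles to treating all fields of a given degree. Call a non-trivial solution \emph{odd} if $a/c$ and $b/c$ are units at every prime above $2$, and \emph{even} otherwise. The Frey curve of an even solution may be congruent to a fixed elliptic curve with multiplicative reduction above $2$. The Frey curve of an odd solution may be congruent to a twist of $Y^2=X(X-1)(X-\lambda)$, where $\lambda$ is an \emph{exceptional unit}, meaning that $\lambda$ and $1-\lambda$ are both units. One exceptional unit is enough to violate the criteria of \cite{FS,SS}. Such units exist in the cubic field of discriminant $-23$, in $\Q(\zeta_{11})^+$, and in infinitely many other cubic and quintic fields. We overcome both obstacles in these degrees.

\begin{theorem}\label{main}
Let $K$ be any number field of degree $3$ or $5$. Assume Conjecture \ref{serreconj} holds for $K(\omega)$. Then the Asymptotic Fermat's Last Theorem holds over $K$.
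\end{theorem}

The proof gives the same result for a field $K$ of arbitrary degree satisfying one of the following conditions.
\begin{enumerate}
\item[(A)] Some prime of $K$ has residue field $\F_2$.
\item[(B)] The prime $2$ is unramified in $K$, and some prime above $2$ has an odd prime residue degree $f$ that divides the residue degree of no other prime above $2$. Moreover, $2^f-1$ is prime or $2$ is a primitive root modulo $f$.
\end{enumerate}
The last requirement in (B) holds for all odd primes $f\leq19$. If a cubic or quintic field does not satisfy (A), then $2$ is unramified with residue degrees $(3)$, $(5)$ or $(2,3)$, so (B) holds. Theorem \ref{main} therefore follows from the next two results.

\begin{theorem}\label{even}
Let $K$ be any number field and assume Conjecture \ref{serreconj} holds for $K(\omega)$. For all sufficiently large $p$, equation \eqref{fermat} has no even solution.
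\end{theorem}

\begin{theorem}\label{odd}
For each $d$ there is a finite set of primes $\mathcal P_d$ with the following property. If $K$ has degree $d$ and satisfies \textup{(A)} or \textup{(B)}, and $p\notin\mathcal P_d$, then \eqref{fermat} has no odd solution.
\end{theorem}

Theorem \ref{odd} is unconditional, and $\mathcal P_d$ does not depend on $K$.

\begin{remark}
The results also cover every quadratic field in which $2$ is not inert, and every field of degree $7$ except those in which $2=\fq_1^2\fq_2$ with $\fq_1,\fq_2$ of norms $4$ and $8$. Conjecture \ref{serreconj} is stronger than the version assumed in \cite{SS,T2}, chiefly because it includes dimension three. Our bound on $p$ is ineffective. We do not prove the conjecture for all number fields; see Remark \ref{limits}.
\end{remark}

For Theorem \ref{even} we attach to a solution a hypergeometric motive of rank three. Unlike that of the Frey curve, its mod $p$ representation is unramified above $2$. The use of hypergeometric families as Frey objects is due to Darmon \cite{Dar}, in rank two, and we take their local monodromy from Katz \cite{Katz}. Excluding a prime of multiplicative reduction by a bound on Hecke eigenvalues is a standard step at odd primes (see \cite[\S2.1]{FK}). The new motive makes it available at $2$.

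For Theorem \ref{odd} we apply quadratic reciprocity in $K(\zeta_p)$ to the symbol $\{1-x,1-y\}$, introduced by Ross \cite{Ross} in $K_2$ of the curve $x^p+y^p=1$. Quadratic reciprocity was used by Terjanian \cite{Ter} for even exponents over $\Q$. In our setting it forces a family of Dedekind sums in characteristic $2$ to vanish. We then compare the sums coming from solutions with \emph{two different exponents}, by a variant of the residue proof of Dedekind's reciprocity law \cite{RG}.

\section{Serre's modularity conjecture}

In this section $L$ is a totally complex number field, so no parity condition arises. We fix $\overline\Q\subset\C$ and an embedding $\overline\Q\hookrightarrow\overline\Q_p$ for each $p$. Congruences between algebraic numbers refer to this embedding. Frobenius elements are geometric.

For an ideal $\cN\subseteq\cO_L$, let $Y_1(\cN)$ be the locally symmetric space for $\GL_n$ over $L$ with level $U_1(\cN)$. A dominant weight $\mu$ gives an integral local system $M_\mu$ on it.

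\begin{definition}
Let $p\geq5$ be unramified in $L$. We call a continuous representation $\rhobar:G_L\to\GL_n(\overline\F_p)$ \emph{admissible of level $\cN$} if its prime-to-$p$ Artin conductor divides $\cN$ and, at every prime above $p$, it is Fontaine--Laffaille with $n$ distinct weights in $\{0,1,2\}$ at each embedding.
\end{definition}

Subquotients of an admissible representation are admissible. We assume the following case of the generalised Serre conjecture. See \cite{ADP,GHS} for the conjecture and its weight recipe in higher dimension, and \cite[Conjecture 3.1]{SS} for the finite flat case in dimension two.

\begin{conjecture}\label{serreconj}
Fix $n\leq3$ and $\cN$. For all sufficiently large $p$, every irreducible admissible $\rhobar:G_L\to\GL_n(\overline\F_p)$ of level $\cN$ arises from a Hecke eigenclass in $H^*(Y_1(\cN),M_\mu\otimes\overline\F_p)$, where $\mu$ is determined by the Fontaine--Laffaille weights. That is, for every prime $\fl\nmid p\cN$, the Hecke polynomial of the class at $\fl$ is $\det(X-\rhobar(\Frob_\fl))$.
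\end{conjecture}

For $n=1$ this is class field theory. All we use about $\mu$ is that it lies in a finite set independent of $p$.

For an isobaric automorphic representation $\Pi$ of $\GL_n$ over $L$, unramified at $\fl$, write $P_\fl(\Pi)$ for the characteristic polynomial of its Satake parameter. We absorb the usual twist by $|\det|^{(1-n)/2}$ into $\Pi$.

\begin{lemma}\label{lift}
Assume Conjecture \ref{serreconj} for $L$, and fix $n\leq3$ and $\cN$. There is a finite set of isobaric representations, unramified outside $\cN$ and with algebraic Satake parameters, with the following property. If $p$ is large and $\rhobar$ is admissible of dimension $n$ and level $\cN$, then some $\Pi$ in the set satisfies
\[
\det(X-\rhobar(\Frob_\fl))\equiv P_\fl(\Pi)\qquad\text{for all }\fl\nmid p\cN .
\]
If $n=2$ and $\rhobar$ is irreducible, then $\Pi$ is cuspidal.
\end{lemma}

\begin{proof}
Taking isobaric sums over the constituents, we may assume that $\rhobar$ is irreducible. The groups $H^*(Y_1(\cN),M_\mu)$ are finitely generated and finite in number, so they have no $p$-torsion for large $p$. The system of eigenvalues then lifts to characteristic zero \cite[Proposition 1.2.2]{AS}, where there are only finitely many systems. By Franke's theorem \cite{Fr}, each comes from an isobaric sum of cuspidal representations. If $n=2$ and this sum is not cuspidal, its summands are algebraic Hecke characters. Then $\rhobar$ is reducible, by Chebotarev and Brauer--Nesbitt.
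\end{proof}

We will use the bound of Jacquet and Shalika \cite[Corollary 2.5]{JS}. A cuspidal representation $\pi$ of $\GL_m$ is a twist of a unitary one. So there is a real number $w(\pi)$ such that, at every unramified $\fl$, the roots $\alpha_i$ of $P_\fl(\pi)$ satisfy
\begin{equation}\label{JS}
\prod_i|\alpha_i|=\norm(\fl)^{m\,w(\pi)},\qquad
\norm(\fl)^{w(\pi)-1/2}<|\alpha_i|<\norm(\fl)^{w(\pi)+1/2}.
\end{equation}

\section{Fermat equation with exponent $p$ and a Frey motive of rank three}

From now on $K$ is a number field and $L=K(\omega)$. In this section and the next, $p$ is large in terms of $K$. Choose once and for all a prime not dividing $6$ in each ideal class of $K$. We scale a non-trivial solution of \eqref{fermat} so that $a,b,c$ are integral and generate one of these primes, $\fm$. The solution is then even exactly when a prime above $2$ divides $abc$.

Let $Y=\PP^1\setminus\{0,1,\infty\}$ over $\Z[\omega,1/3]$. For $t\in Y$, let $S_t$ be the closure of $x_1x_2x_3=t$ in $(\PP^1)^3$. It is a smooth toric surface whose boundary $B$ is a hexagon of lines. Put
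\[
g=(1-x_1)(1-x_2)(1-x_3).
\]
The divisor of $g$ is $C-B$, where $C$ is the union of the three curves $x_i=1$. These have no common point because $t\neq1$, and $B+C$ has normal crossings relative to $Y$. The normalised cover $z^3=g$ of $S_t$ has only toric singularities, lying above the nodes of $B+C$. Their toric resolution is a smooth projective family of surfaces $\cX\to Y$ with an action of $\mu_3$.

Fix a character $\chi:\mu_3\to\overline\Q_p^{\,*}$ of order $3$, and let $\cV$ be the $\chi$-part of the relative $p$-adic $H^2$ of $\cX$. The group $\mu_3$ acts trivially on the cohomology of the preimage of $B+C$. Hence
\[
\cV_t=H^2_c\big(S_t\setminus(B\cup C),\mathcal L_{\chi(g)}\big),
\]
where $\mathcal L_{\chi(g)}$ is the Kummer sheaf. Its other cohomology groups vanish, because the surface is affine and the sheaf is ramified along every boundary component. We need three properties of $\cV$.

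\begin{itemize}
\item \emph{Monodromy.} The sheaf $\cV$ is the threefold multiplicative convolution of $\mathcal L_{\chi(1-x)}$, so it is hypergeometric. By \cite[Theorem 8.4.2]{Katz}, in every characteristic other than $3$ and $p$ it is tame of rank $3$. Its monodromy at $0$ is a single unipotent block. Its monodromy at $1$ is a pseudoreflection of determinant $\chi^{\pm3}=1$. Both are therefore unipotent and non-trivial. By specialisation the same holds in characteristic zero.

\item \emph{Hodge numbers.} Since $C\sim B\sim-K_{S_t}$, both non-trivial eigensheaves of the cover are isomorphic to $\cO(K_{S_t})$. Each of $\chi,\chi^{-1}$ thus contributes $1$ to $h^{0,2}(\cX_t)$. So $\cV$ has Hodge numbers $(1,1,1)$.

\item \emph{Symmetry.} The substitution $x_i\mapsto1/x_i$ sends $g$ to $-g/t$. Hence $\cV_t\cong\cV_{1/t}\otimes\chi(-t)$, where $\chi(\alpha)$ denotes the cubic Kummer character of $\alpha$.
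\end{itemize}

The next lemma is the analogue of the finite flatness of the Frey curve at $p$.

\begin{lemma}\label{FL}
Let $p$ be large and let $k/\Q_p$ be a finite unramified extension containing $\omega$. Let $\tau\in\cO_k\setminus\{0,1\}$ be such that $\tau$ and $1-\tau$ are $p$-th powers. Then the reduction of $\cV_\tau$ is Fontaine--Laffaille with weights $0,1,2$.
\end{lemma}

\begin{proof}
We use Faltings's comparison theorem \cite[Chapter II and Theorem 6.2]{Fal}; see also \cite{LYZ}. For a projective semistable family of surfaces over a smooth curve over $\cO_k$, and large $p$, it says that the logarithmic de Rham $H^2$ is a logarithmic Fontaine--Faltings module whose associated local system is the \'etale $H^2$. Passing to the local system commutes with pull-back. A module without poles restricts at any $\cO_k$-point to a Fontaine--Laffaille module. This settles the case where $\tau$ and $1-\tau$ are units.

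Otherwise $\tau$ reduces to $0$ or $1$. Let $z=t$ or $z=1-t$ be the coordinate at that point. In characteristic zero, $\cX$ has a semistable model at $u=0$ after a base change $z=u^m$. This model is independent of $p$, and it spreads out to $\cO_k$ when $p$ is large. The assertion is insensitive to unramified extensions, so we may assume $\mu_m\subset k$.

The logarithmic de Rham $H^2$ of the model is the spreading out of Deligne's canonical extension of the Gauss--Manin connection. Let $\cM$ be its $\chi$-part. The monodromy of $\cV$ is already unipotent on the $z$-line. Hence $\cM$, with its connection and filtration, is the pull-back of the canonical extension $\cM_0$ on the $z$-line.

Take the Frobenius lifts $u\mapsto u^p$ and $z\mapsto z^p$. Where $u$ is a unit, the Frobenius of $\cM$ and the comparison isomorphism are pulled back from those of $\cX\to Y$. They are therefore compatible with the descent datum given by $\mu_m$. So $\cM_0$ is a logarithmic Fontaine--Faltings module with local system $\cV$.

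Pull $\cM_0$ back along $z=X^p$ and reduce modulo $p$. As $dz/z=p\,dX/X$, the resulting module has no pole at $X=0$. By hypothesis $\tau$ is the image of an $\cO_k$-point of the $X$-line. Restricting to this point proves the lemma.
\end{proof}

For a solution $(a,b,c)$ put $t=-a^p/c^p$, and define a representation of $G_L$ by
\begin{equation}\label{rho}
\rho=\cV_t\otimes\chi(c^p)\cong\cV_{1/t}\otimes\chi(a^p).
\end{equation}
Write $\rhobar$ for its reduction.

\begin{proposition}\label{frey}
The representation $\rhobar$ is admissible of a level that is supported on $3\fm$ and depends only on $K$ and $\fm$. Let $\fl\nmid3p\fm$ be a prime of $L$, possibly above $2$.
\begin{enumerate}
\item[(i)] If $\fl\nmid abc$, then $\det(X-\rho(\Frob_\fl))$ has coefficients in $\Z[\omega]$, and its roots have absolute value $\norm(\fl)$.
\item[(ii)] If $\fl\mid abc$, then two of the eigenvalues of $\rhobar(\Frob_\fl)$ have ratio $\norm(\fl)$.
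\end{enumerate}
\end{proposition}

\begin{proof}
At a prime not dividing $3\fm$, one of $a,c$ is a unit. By \eqref{rho}, $\rho$ is locally an unramified twist of $\cV_\tau$, where $\tau\in\{t,1/t\}$ is integral. Both $\tau$ and $1-\tau$ are $p$-th powers. Lemma \ref{FL} gives the condition above $p$.

If $\fl\nmid3p\,abc$, then $\cX_\tau$ has good reduction at $\fl$. The traces of the powers of Frobenius are character sums in $\Z[\omega]$, and (i) follows from the Weil conjectures.

Suppose that $\fl\nmid3p\fm$ divides $abc$. Then $\tau$ meets $0$ or $1$ with a positive multiplicity $e$ divisible by $p$. By Abhyankar's lemma, inertia at $\fl$ acts through its tame quotient, and a generator acts by $T^e$, where $T$ is the local monodromy of $\cV$. As $T$ is unipotent of size $3$, we have $T^p\equiv1$. So $\rhobar$ is unramified at $\fl$. As $T\neq1$, the monodromy operator of $\rho$ is non-zero. A Frobenius lift therefore has two eigenvalues with ratio $\norm(\fl)$, and (ii) follows by reduction.

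It remains to bound the conductor at a prime $v\mid3\fm$. Let $W_\ell$ be the six-dimensional part of $H^2(\cX_t,\Q_\ell)$ on which $\mu_3$ acts non-trivially. By \cite{Och}, the alternating trace of an element of inertia on the compactly supported cohomology of a variety over $L_v$ is independent of $\ell$, for $v\nmid\ell$. Applying this to $S_t\setminus(B\cup C)$ and its triple cover shows that the traces of inertia on $W_\ell$ are independent of $\ell$.

Over an extension of $L_v$ of degree at most $\#\GL_6(\Z/4\Z)$, the action on a lattice in $W_2$ is trivial modulo $4$. Inertia is quasi-unipotent, so over this extension it is unipotent on $W_2$. By comparing traces, it is unipotent on $W_p$. Thus $\rho$ becomes tame over an extension of $L_v$ of bounded degree. There are finitely many such extensions, so the conductor at $v$ is bounded.
\end{proof}

\section{The proof of Theorem \ref{even}}

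Suppose there are even solutions for infinitely many $p$. Passing to an infinite subset, we may assume that $\fm$ is fixed and that a fixed prime $\fq\mid2$ of $L$ divides $abc$. Fix also a prime $\fl\nmid6\fm$ of $L$. We will repeatedly use the fact that a fixed algebraic number which is congruent to $0$ for infinitely many $p$ is $0$.

\medskip
\textbf{(i)} We first show that $\fl\nmid abc$ for large $p$. Consider the Frey curve
\[
E:Y^2=X(X-a^p)(X+b^p)
\]
over $L$. It is semistable outside $2\fm$. Its mod $p$ representation is unramified outside $2p\fm$, has bounded conductor, and is finite flat above $p$ \cite[Section 5]{SS}. So $H^1(E,\overline\F_p)$ is admissible of a fixed level supported on $2\fm$.

The valuation $v_\fq(j(E))=8v_\fq(2)-2p\,v_\fq(abc)$ is negative and prime to $p$. An elliptic curve that is semistable above $p$ and potentially multiplicative at $\fq$ has irreducible $p$-torsion once $p$ exceeds a bound depending on $L$ and $\fq$. This is \cite[Proposition 6.1]{SS}, applied over the Galois closure of $L$. Inertia at $\fq$ contributes an element of order $p$, so the representation is absolutely irreducible. Lemma \ref{lift} attaches to it a cuspidal $\Pi'$ from a finite set.

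If $\fl\mid abc$, then $E$ is multiplicative at $\fl$. The roots $\alpha,\beta$ of $P_\fl(\Pi')$ then satisfy
\[
(\alpha-\norm(\fl)\beta)(\beta-\norm(\fl)\alpha)\equiv0 .
\]
The left side is non-zero by \eqref{JS}, so this happens for only finitely many $p$.

\medskip
\textbf{(ii)} Now apply Lemma \ref{lift} to the three-dimensional representation $\rhobar$, which need not be irreducible. For infinitely many of our $p$ we obtain the same isobaric sum $\Pi=\pi_1\boxplus\dots\boxplus\pi_k$ of cuspidal representations. It is unramified at both $\fl$ and $\fq$.

Only finitely many polynomials satisfy the conditions of Proposition \ref{frey}(i). By step (i), $P_\fl(\Pi)$ is congruent to one of them for infinitely many $p$, and so equals it. All its roots therefore have absolute value $\norm(\fl)$, which gives $w(\pi_i)=1$ for every $i$. By \eqref{JS}, the roots $\alpha_1,\alpha_2,\alpha_3$ of $P_\fq(\Pi)$ satisfy
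\[
\norm(\fq)^{1/2}<|\alpha_i|<\norm(\fq)^{3/2}.
\]
Hence $\prod_{i\neq j}(\alpha_i-\norm(\fq)\alpha_j)\neq0$. By Proposition \ref{frey}(ii), this number is congruent to $0$ for infinitely many $p$. This contradiction proves Theorem \ref{even}. \qed

\section{Quadratic reciprocity and Asymptotic Fermat}

In this section we prove Theorem \ref{odd}. No conjecture is assumed. Put $x=-a/c$ and $y=-b/c$, so that $x^p+y^p=1$. We write $(\ ,\ )_v$ for the quadratic Hilbert symbol.

\begin{lemma}\label{global}
Let $p$ be an odd prime, let $F$ be a number field containing $\mu_p$, and let $x,y\in F^*$ satisfy $x^p+y^p=1$. Then, for all $\zeta,\zeta'\in\mu_p$,
\[
\prod_{v\mid2}(1-\zeta x,1-\zeta'y)_v=1 .
\]
\end{lemma}

\begin{proof}
Replacing $(x,y)$ by $(\zeta x,\zeta'y)$, we may assume $\zeta=\zeta'=1$. The field $F$ is totally complex. By Hilbert reciprocity it suffices to show that the symbol is trivial at each finite $v\nmid2$.

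Suppose that $x$ and $y$ are integral at $v$. If $1-x$ and $1-y$ are units, the symbol is trivial. If $x\equiv1$, then $y\equiv0$, so $1-y$ is a square in $F_v$. The case $y\equiv1$ is symmetric.

Otherwise $v(x)=v(y)<0$. Then $(-x/y)^p=1-y^{-p}$ is a square, and so is $-x/y$ because $p$ is odd. Therefore $(1-x,1-y)_v=(-x,-y)_v=(-x,x)_v=1$.
\end{proof}

We next compute the symbols above $2$. Let $\Q_2^{\rm nr}$ be the maximal unramified extension of $\Q_2$, with Frobenius automorphism $\varphi$ lifting $u\mapsto u^2$. For a unit $u$ define $\theta(u)\in\overline\F_2$ by
\[
\varphi(u)/u^2\equiv1+2\theta(u)\pmod4 .
\]
Then $\theta$ is a homomorphism and vanishes on roots of unity of odd order. Define rational functions over $\overline\F_2$ by
\[
\Theta(U,\xi)=\frac{U}{1+U}+\xi\,\frac{U^2}{(1+U)^2},\qquad
\psi(U)=\frac{U}{(1+U)^2}=\psi(U^{-1}).
\]

\begin{lemma}\label{local}
Let $u,u'$ be units in a finite unramified extension of $\Q_2$ with residue field $\F$.
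\begin{enumerate}
\item[(i)] We have $(u,u')=(-1)^{\Tr_{\F/\F_2}(\theta(u)\theta(u'))}$.
\item[(ii)] If $1-u$ is a unit, then $\theta(1-u)=\Theta(\overline u,\theta(u))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is classical. Roots of unity of odd order are squares, so we may take $u=1-2\alpha$ and $u'=1-2\beta$. Then $\theta(u)=\overline\alpha^2$ and $\theta(u')=\overline\beta^2$. For integral $\gamma$, the extension obtained by adjoining $\sqrt{1-4\gamma}$ is unramified, and it is trivial exactly when $\Tr\overline\gamma=0$. This proves (i) if $\overline\alpha=0$. Otherwise $\varpi=-2\alpha u'/u$ is a uniformiser, and $1-\varpi=(1-4\alpha\beta)/u$. The Steinberg relations give
\[
(u,u')=(u,\varpi)=(1-4\alpha\beta,\varpi)=(-1)^{\Tr(\overline\alpha\overline\beta)} .
\]
Part (ii) follows from $\varphi(1-u)-(1-u)^2\equiv2u(1-u)-2\theta(u)u^2\pmod4$.
\end{proof}

Suppose that $2$ is unramified in $K$ and that $(x,y)$ comes from an odd solution. For each embedding $\sigma:K\to\Q_2^{\rm nr}$ put
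\[
x_\sigma=\overline{\sigma x},\qquad y_\sigma=\overline{\sigma y},\qquad
\xi_\sigma=\theta(\sigma x),\qquad\eta_\sigma=\theta(\sigma y).
\]
Since $x_\sigma^p+y_\sigma^p=1$ and $x_\sigma y_\sigma\neq0$, we have $x_\sigma^p,y_\sigma^p\notin\F_2$. We call the multiset of the quadruples $(x_\sigma,y_\sigma,\xi_\sigma,\eta_\sigma)$ the \emph{type} of the solution. For fields of a given degree there are finitely many types.

Apply Lemma \ref{global} to each factor of the algebra $K\otimes\Q(\mu_p)$. The homomorphisms from this algebra to $\Q_2^{\rm nr}$ correspond to pairs consisting of an embedding $\sigma$ and a primitive $p$-th root of unity. Writing out the traces in Lemma \ref{local}, we obtain
\begin{equation}\label{law}
\sum_\sigma\ \sum_{\substack{Z\in\overline\F_2\\ Z^p=1,\ Z\neq1}}
\Theta(x_\sigma Z^s,\xi_\sigma)\,\Theta(y_\sigma Z^r,\eta_\sigma)=0
\qquad\text{for all }r,s\in\Z .
\end{equation}
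We have no closed formula for these sums. There is one, however, for the difference between the sums for two exponents $p$ and $p'$, provided that $r$ contains one factor of $2$ fewer than $p'-p$.

\begin{lemma}\label{two}
Let $N,k,s,p$ be odd positive integers, let $r$ be an even positive integer, and put $p'=p+2rsNk$. Let $x,y,\xi,\eta\in\overline\F_2$ satisfy $x^N=y^N=1$ and $x^p,y^p\neq1$. Put $G(Z)=\Theta(xZ^s,\xi)\,\Theta(yZ^r,\eta)$. Then
\[
\sum_{Z^p=1}G(Z)+\sum_{Z^{p'}=1}G(Z)=\eta\sum_{z\,:\ xz^s=yz^r=1}\psi(z^p).
\]
\end{lemma}

\begin{proof}
Put $\delta=p'-p$. We apply the residue theorem to
\[
\Omega=G(Z)\left(\frac1{1+Z^p}+\frac1{1+Z^{p'}}\right)\frac{dZ}Z
=G(Z)\,\frac{Z^p(1+Z^\delta)}{(1+Z^p)(1+Z^{p'})}\,\frac{dZ}Z .
\]
This differential is regular at $0$ and $\infty$. Since $x^{p'}=x^p\neq1$ and $y^{p'}=y^p\neq1$, the function $G$ has no pole on $\mu_p\cup\mu_{p'}$. The residues of $\Omega$ at these points add up to the left side of the formula.

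Put $W=yZ^r$ and $n=sNk$. Then $n$ is odd and $Z^\delta=W^{2n}$. Therefore
\[
D(Z):=(1+Z^\delta)\,\Theta(yZ^r,\eta)=(1+W^n)^2\,\Theta(W,\eta)
\]
is a polynomial in $W$. It takes the value $\eta$ at $W=1$, and $0$ at the other $n$-th roots of unity. So the remaining poles of $\Omega$ are at points $z$ with $xz^s=1$, and they have order at most $2$.

At such a point $W^n=1$. Thus $D(z)=\eta$ if $yz^r=1$, and $D(z)=0$ otherwise. Both $D(Z)$ and $Z^\delta$ are polynomials in $Z^2$, so $D(Z)\equiv D(z)$ and $Z^\delta\equiv1$ modulo $(Z-z)^2$. The residue of $\Omega$ at $z$ is therefore $D(z)$ times that of
\[
\Theta(xZ^s,\xi)\,\frac{Z^{p-1}}{(1+Z^p)^2}\,dZ .
\]
The term containing $\xi$ is the square of a rational function times $dZ$, so it has no residue. With $U=xZ^s$, the other term is $\psi(Z^p)\,dU/(1+U)$, whose residue is $\psi(z^p)$.
\end{proof}

\begin{lemma}\label{span}
Let $f$ be an odd prime such that $2^f-1$ is prime or $2$ is a primitive root modulo $f$. Let $A\neq1$ be a subgroup of $\F_{2^f}^*$, and let $\eta\in\F_{2^f}$. If $\Tr(\eta\,\psi(h))=0$ for every generator $h$ of $A$, then $\eta\in\F_2$.
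\end{lemma}

\begin{proof}
Let $H$ be the kernel of the trace to $\F_2$. Its orthogonal complement is $\F_2$, so it suffices to show that the $\psi(h)$ span $H$. With $T=h/(1+h)$ we have $\psi(h)=T+T^2\in H\setminus\{0\}$.

If $2^f-1$ is prime, then $h$ and $T$ run through $\F_{2^f}\setminus\F_2$, and every non-zero element of $H$ occurs. If $2$ is a primitive root modulo $f$, the normal basis theorem shows that $H$ is irreducible under Frobenius. The span is non-zero and stable under Frobenius, so it is $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
Under (A) there is no odd solution at all, since $1+1\neq1$ in $\F_2$. Suppose that infinitely many primes are exponents of odd solutions over fields of degree $d$ satisfying (B). The field may vary with the prime. Passing to an infinite subset, we may assume that the type, the residue degrees above $2$ and the prime $f$ are always the same.

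Let $N'$ be the product of $2^{f'}-1$ over the residue degrees $f'$ of the other primes above $2$, and put $N=(2^f-1)N'$. By (B), $N'$ is coprime to $2^f-1$. All the $x_\sigma,y_\sigma$ are $N$-th roots of unity. Choose two of our primes with
\[
N<p<p',\qquad p\equiv p'\pmod{N\cdot(4N^2)!},
\]
and put $\nu=v_2(p'-p)\geq2$. We work with the field and the solution belonging to $p$. Fix an embedding $\sigma_0$ inducing the prime of degree $f$. Let $A\subseteq\F_{2^f}^*$ be the group generated by $x_{\sigma_0}$ and $y_{\sigma_0}$, and let $M>1$ be its order.

Let $h$ be any generator of $A$. Write $x_{\sigma_0}=h^i$ and $y_{\sigma_0}=h^j$, so that $\gcd(i,j,M)=1$. Choose an odd positive $s\leq2N$ with
\[
s\equiv i\pmod M,\qquad s\equiv0\pmod{N'} .
\]
Let $s_1$ be the largest divisor of $s$ prime to $M$; it is a multiple of $N'$. Choose an odd positive $r_0\leq2Ms_1\leq4N^2$ such that $r=2^{\nu-1}r_0$ satisfies
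\[
r\equiv j\pmod M,\qquad r\equiv1\pmod{s_1}.
\]
Then $\gcd(r,s)=1$, so $r_0s$ divides $(4N^2)!$. Hence $p'-p=2rsNk$ with $k$ odd.

Add the identities \eqref{law} for $p$ and $p'$. The two solutions have the same type, so the summands are the same rational functions. We may insert the two terms with $Z=1$, since they cancel. Lemma \ref{two} gives
\[
\sum_\sigma\eta_\sigma\sum_{z\,:\ x_\sigma z^s=y_\sigma z^r=1}\psi(z^p)=0 .
\]
As $r$ and $s$ are coprime, each inner sum has at most one term, and it has none unless $x_\sigma^r=y_\sigma^s$.

If $\sigma$ induces one of the other primes above $2$, then $x_\sigma^r=x_\sigma\neq1=y_\sigma^s$, so $\sigma$ contributes nothing. The remaining embeddings are $\varphi^m\sigma_0$ for $0\leq m<f$. For these, $z=h^{-2^m}$ and $\eta_\sigma=\eta_{\sigma_0}^{2^m}$. We conclude that
\[
\Tr_{\F_{2^f}/\F_2}\big(\eta_{\sigma_0}\,\psi(h^p)\big)=0 .
\]
Since $p\nmid M$, the element $h^p$ runs through all generators of $A$. Lemma \ref{span} gives $\eta_{\sigma_0}\in\F_2$. Exchanging $x$ and $y$ in both solutions gives $\xi_{\sigma_0}\in\F_2$.

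Finally, apply $\theta\circ\sigma_0$ to the equation $y^p=1-x^p$. As $p$ is odd, Lemma \ref{local}(ii) yields
\[
\eta_{\sigma_0}=T+\xi_{\sigma_0}T^2,\qquad T=\frac{x_{\sigma_0}^p}{1+x_{\sigma_0}^p}.
\]
So $T$ has degree at most $2$ over $\F_2$. It lies in $\F_{2^f}$ with $f$ odd, so $T\in\F_2$. This contradicts $x_{\sigma_0}^p\notin\F_2$, and completes the proofs of Theorems \ref{odd} and \ref{main}.
\end{proof}

\begin{remark}\label{limits}
The proof bounds the cardinality of $\mathcal P_d$ effectively, but not its largest element. Some restriction on $K$ in Theorem \ref{odd} is necessary, because $(1,\omega,\omega^2)$ is an odd solution for every $p\geq5$. Moreover, \eqref{law} says nothing when every quadruple of the type has even multiplicity. So the method does not exclude odd solutions over general fields of even degree. In particular it does not exclude them over the imaginary quadratic fields in which $2$ is inert.
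\end{remark}

\end{document}
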